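\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sandpile groups and symmetric matrices]{Sandpile Groups of Sparse Random Graphs and Symmetric Matrices over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random graph on $n$ vertices with edge probability $\pi$, and put $\alpha=\pi(1-\pi)$. We show that its sandpile group is cyclic with probability $\prod_{i\ge1}\zeta(2i+1)^{-1}+O(ne^{-c\alpha n})$. This determines the limit down to a constant multiple of the connectivity threshold. We obtain the same error term for the law of the group modulo any integer up to $e^{c\alpha n}$, and for the corank of a symmetric matrix with iid $\alpha$-dense entries over any finite field. All constants are absolute.
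\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal G$ be the random graph on $[n]$ whose edges are present independently with probability $\pi$, and put $\alpha=\pi(1-\pi)$. Deleting the last row and column of its Laplacian $L$ gives the \emph{reduced Laplacian}, whose cokernel is the \emph{sandpile group} $S(\mathcal G)$. For a connected graph this is a finite group whose order is the number of spanning trees. Lorenzini \cite{Lor} asked how often it is cyclic. Our main result answers this question for sparse random graphs, with an exponential rate.

\begin{theorem}\label{thm:cyclic}
For all $n$ and all $0<\pi<1$,
\[
\Pb(S(\mathcal G)\text{ is cyclic})=\prod_{i=1}^\infty\zeta(2i+1)^{-1}+O(ne^{-c\alpha n}).
\]
Here and in the next two theorems, $c>0$ and the implied constant are absolute.
\end{theorem}

The limit, about $0.7935$, was conjectured for fixed $\pi$ by Clancy, Kaplan, Leake, Payne and Wood \cite{CKLPW}. Wood \cite{Wood} found the limiting law of each Sylow subgroup, which gives the upper bound. Nguyen and Wood \cite{NW25} then proved the limit for dense graphs, without a rate. Shen \cite{Shen} recently asked for any nontrivial error bound in such global problems.

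Theorem~\ref{thm:cyclic} gives the limit whenever $\alpha\ge C\log n/n$. This range is optimal up to the value of $C$, because for $\pi=\frac12\log n/n$ there are many isolated vertices. We do not determine the best $C$.

The proof also gives local statistics. Let $R$ be $\F_q$ or $\Z/m\Z$. Following Maples \cite{Map}, call a random element of $R$ \emph{$\alpha$-dense} if it lies in each coset of each proper additive subgroup with probability at most $1-\alpha$. In the \emph{symmetric model}, $A$ is an $n\times n$ symmetric matrix over $R$ whose entries on and above the diagonal are iid and $\alpha$-dense. In the \emph{graph model}, $A$ is the reduced Laplacian modulo $m$. Let $\Gamma=\prod_p\Gamma_p$, where the $\Gamma_p$ are independent finite abelian $p$-groups with Wood's law
\[
\Pb(\Gamma_p\cong G)=\frac{\#\{\text{perfect symmetric pairings on }G\}}{|G|\,|\Aut G|}\prod_{i=1}^\infty(1-p^{1-2i}).
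\]

\begin{theorem}\label{thm:local}
Let $R=\Z/m\Z$ with $m\le e^{c\alpha n}$. In both models, the total variation distance between the laws of $\operatorname{coker}A$ and $\Gamma/m\Gamma$ is $O(ne^{-c\alpha n})$.
\end{theorem}

Over a field no restriction on the size is needed.

\begin{theorem}\label{thm:field}
In the symmetric model over any finite field $\F_q$,
\[
\sum_{k\ge0}\left|\Pb(\corank A=k)-\frac{\prod_{i\ge1}(1-q^{1-2i})}{\prod_{i=1}^k(q^i-1)}\right|=O(ne^{-c\alpha n}).
\]
\end{theorem}

Ferber, Jain, Sah and Sawhney \cite{FJSS}, improving earlier work of Maples, obtained this law for sign matrices over $\F_p$ with $2<p\le\exp(cn^{1/4})$, with error $\exp(-cn/\log p)$. For fixed primes, Shen \cite{Shen} gave a rate for symmetric cokernels that is exponential at odd primes and $\exp(-c\sqrt n)$ at $2$. He asked for an exponential rate at $2$, even for the corank over $\F_2$, and raised the problems of absolute constants, large primes and sparse entries. Jung, Lee and Yu \cite{JLY} found the sharp sparsity threshold at a fixed prime for symmetric matrices with independent entries.

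Over the reals, exponential singularity bounds are due to Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}; see \cite{LYY} for general entries and \cite{OAI} for the sharp rate for signs. These bounds do not control singularity modulo a prime, which is a more likely event.

Our starting point is the method of \cite{Map} for matrices without symmetry. There subspaces are classified as sparse, unsaturated, semi-saturated or saturated. The semi-saturated ones are enumerated, and the unsaturated ones are removed by swapping columns for lazier ones, as in \cite{KKS,TV}. We make two additions. First, we strengthen the method so that it computes the second moment of the size of the kernel over exponentially large rings. This uses a version over finite rings of the high-dimensional swapping inequality of Hunter, Kwan, Sauermann and Sawhney \cite{HKSS}. Second, we transfer that moment to symmetric matrices. As in \cite{CJMS}, we compare $A$ with a single lazy off-diagonal block $H$, which acts on one vector from the left and on another from the right. The left and right kernels of $H$ have essentially the same size, and all its Fourier coefficients are nonnegative. So the one-sided moment controls the two-sided problem.

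For a fixed modulus $m$ the entries need not be identically distributed. Independent $\alpha$-dense entries have nontrivial Fourier coefficients of modulus at most $e^{-\alpha/m^2}$ \cite[Lemma 4.2]{Wood}. They therefore satisfy \eqref{eq:fourier} below with the function $\psi$ of a variable that is uniform with probability $\alpha/m^2$ and zero otherwise. Section~\ref{sec:small} uses nothing else about the entries in the symmetric model. Theorem~\ref{thm:local} thus holds for them with $\alpha/(2m^2)$ in place of $\alpha$, which covers Shen's question over $\F_2$ as he posed it.

\section{Reduction of Theorem~\ref{thm:local} to a moment estimate}\label{sec:small}

By decreasing $c$, we may assume throughout that $n$ is large and that $\alpha n\ge C_0\log n$ for a large absolute constant $C_0$. A quantity is \emph{negligible} if it is $O(e^{-c\alpha n})$ for some absolute $c>0$. Fixed powers of $n$ can then be absorbed.

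Fix an additive character $e$ of $R$ such that every character has the form $x\mapsto e(ax)$. Let $\xi$ be an entry of $A$ in the symmetric model, and an edge indicator in the graph model. In both cases $\xi$ is $\alpha$-dense. With $\tilde\xi$ an independent copy, put
\[
\psi(x)=1-|\E e(x\xi)|^2=\tfrac12\E|1-e(x(\xi-\tilde\xi))|^2,\qquad \Psi(\theta)=\sum_i\psi(\theta_i).
\]
The function $\Psi^{1/2}$ is even and subadditive, and
\begin{equation}\label{eq:fourier}
|\E e(x\xi)|\le e^{-\psi(x)/2}\le1-\psi(x)/4.
\end{equation}
The mean of $1-\psi$ over a coset of a subgroup is at most the probability that $\xi-\tilde\xi$ annihilates that subgroup. Hence
\begin{equation}\label{eq:mean}
\psi\text{ has mean at least }\alpha\text{ on every coset of a nonzero additive subgroup.}
\end{equation}

For $0<t\le1/2$, a vector or matrix is \emph{$t$-lazy} if its entries are independent, each being a copy of $\xi-\tilde\xi$ with probability $t$ and zero otherwise. A $t$-lazy vector $Y$ has Fourier transform $f_t(\theta)=\prod_i(1-t\psi(\theta_i))$, and
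\[
e^{-2t\Psi}\le f_t\le e^{-t\Psi}.
\]
For a submodule $K\le R^n$ define
\[
Z_t(K)=\sum_{\theta\in K}f_t(\theta),\qquad \rho_t(K)=\Pb(Y\perp K)=Z_t(K)/|K|.
\]
We abbreviate $\rho_t(Rv)$ to $\rho_t(v)$, and likewise for $Z_t$. The probability $\rho_t(K)$ decreases as $t$ or $K$ increases. If $X$ has iid entries distributed as $\xi$, Fourier inversion shows that every atom of $X\cdot v$ is at most $\rho_{1/2}(v)$.

For a maximal ideal $\m$, the annihilator $R[\m]$ of $\m$ is a line over $R/\m$. We use Odlyzko's bound \cite{Odl}: modulo $\m$, a $t$-lazy vector lies in a given subspace of codimension $k$ with probability at most $(1-t\alpha)^k$. Indeed, $k$ of its coordinates are then determined by the others.

Let $A_r$ be the upper left $r\times r$ corner of $A$. To \emph{border} a symmetric matrix is to append a uniformly random last column and the matching row. Bordering is a Markov kernel on classes under congruence $A\mapsto U^TAU$.

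\begin{proposition}\label{prop:step}
There is an absolute $d_0>0$ such that the following holds in both models when $|R|\le e^{d_0\alpha n}$ and $r\ge\lfloor n/4\rfloor$. The congruence class of $A_{r+1}$ and that of the bordered matrix $A_r$ have laws at negligible total variation distance.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:local}, and of Theorem~\ref{thm:field} for $q\le e^{d_0\alpha n}$]
By Proposition~\ref{prop:step} we may replace $A$ by the matrix obtained from $A_{\lfloor n/4\rfloor}$ by repeated bordering. Condition on that corner. The borders are independent over the local factors of $R$, so consider one factor, with residue field of size $q$.

The corner is congruent to the direct sum of an invertible matrix and a matrix $B\equiv0\bmod\m$. Eliminating the invertible summand leaves $\left(\begin{smallmatrix}B&X\\X^T&W\end{smallmatrix}\right)$, with $X$ and $W$ independent and uniform. Except with probability $q^{1-n/2}$, the matrix $X$ has full row rank modulo $\m$, and a change of basis gives $X=(I\ \ 0)$. The block $\left(\begin{smallmatrix}B&I\\I&W_{11}\end{smallmatrix}\right)$ is invertible. Its Schur complement is a uniform symmetric matrix of size $N\ge n/2-1$.

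The law of the cokernel of such a matrix is within $O(q^{-N})$ of its limit. For $\F_q$ this is \cite[Theorem 4.1]{FG}. Over $\Z_p$, the exact formula of \cite[Theorem 2]{CKLPW} gives each group of rank $k$ at least $1-2p^{k-N-1}$ times its limiting probability, and $p^k$ has mean $2$ under the limit law. The errors from all local factors sum to $O(2^{-n/2})$.
\end{proof}

We deduce Proposition~\ref{prop:step} from a statement in which symmetry plays no part. Put $t_0=1/64$.

\begin{proposition}\label{prop:moment}
If $|R|\le e^{d_0\alpha n}$ and $d_0$ is small enough, then
\[
\sum_{v,w\in R^n}\bigl(\rho_{t_0}(K)^n-|K|^{-n}\bigr),\qquad K=Rv+Rw,
\]
is negligible.
\end{proposition}

Since $d_0$ may be decreased, we can absorb fixed powers of $|R|$ in the rest of this section. We can also apply the proposition in any dimension that is a fixed fraction of $n$.

\subsection{From two sides to one}\label{sec:twosided}

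Cut an ordered index set of size $r$ into an initial segment of size $\lfloor r/2\rfloor$ and a final segment of size $\lceil r/2\rceil$. In the symmetric model, let $v',v''$ be the restrictions of a vector $v$ to the two segments. In the graph model, let them be the vectors of consecutive differences of $v$ within the two segments. Their lengths satisfy $h_1\le h_2\le h_1+1$. Put
\[
\Phi_t(v,w)=\prod_{i\le h_1,\ j\le h_2}\bigl(1-t\psi(v'_iw''_j+w'_iv''_j)\bigr).
\]
If $H$ is a $t$-lazy $h_1\times h_2$ matrix, Fourier inversion gives
\begin{equation}\label{eq:g}
g_t(v):=\Pb(Hv''=0,\ H^Tv'=0)=|R|^{-r}\sum_{w\in R^r}\Phi_t(v,w).
\end{equation}

The variable $\xi_{ij}$ attached to a pair $i<j$ enters $w^TAv$ with coefficient $\phi_{ij}=v_iw_j+v_jw_i$ in the symmetric model, and $\phi_{ij}=(v_i-v_j)(w_i-w_j)$ in the graph model. With $i$ ranging over the first segment and $j$ over the second, we claim that
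\begin{equation}\label{eq:dom}
\prod_{i,j}|\E e(\phi_{ij}\xi_{ij})|\le\Phi_{t_0}(v,w).
\end{equation}
In the symmetric model this is immediate from \eqref{eq:fourier}. In the graph model each $v'_iw''_j+w'_iv''_j$ is an alternating sum of four of the $\phi$'s, and each $\phi$ occurs in at most four such sums. Thus $\sum\psi(v'_iw''_j+w'_iv''_j)\le16\sum\psi(\phi_{ij})$, and \eqref{eq:dom} follows.

Call $(v,w)$ \emph{degenerate} if all the $v'_iw''_j+w'_iv''_j$ vanish. By the Smith normal form $|\ker H|=|R|^{h_2-h_1}|\ker H^T|$. So for $t=t_0$,
\[
\E\,|\ker H|\,|\ker H^T|=|R|^{h_2-h_1}\sum_{x,y\in R^{h_1}}\rho_{t_0}(Rx+Ry)^{h_2}.
\]
By \eqref{eq:g}, the left side equals $|R|^{h_1+h_2-2r}\sum_{v,w}\Phi_{t_0}(v,w)$. Both identities hold for a uniform matrix $H$, with $|K|^{-1}$ in place of $\rho_{t_0}(K)$ and the indicator of degeneracy in place of $\Phi_{t_0}$. Subtract the uniform identity from the lazy one. Since $a^{h_2}-b^{h_2}\le2(a^{h_1}-b^{h_1})$ for $0\le b\le a\le1$, Proposition~\ref{prop:moment} shows for $r\ge\lfloor n/4\rfloor$ that
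\begin{equation}\label{eq:nondeg}
|R|^{-r}\sum_{(v,w)\text{ nondegenerate}}\Phi_{t_0}(v,w)\quad\text{is negligible.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Condition on $A_r$, regarded as an integer matrix in the graph model. Let $(y,z)$ be the last column of $A_{r+1}$ and let $(\tilde y,\tilde z)$ be a conditionally independent copy. The maps
\[
(y,z)\mapsto(y+A_rv,\ z+2v\cdot y+v^TA_rv),\qquad v\in R^r,
\]
form a group action and preserve the congruence class of $A_{r+1}$. Apply one with $v$ uniform, and let $\nu$ be the conditional law of the result. Then
\[
|R|^{r+1}\|\nu\|_2^2=|R|\sum_v\Pb\bigl(A_rv=\tilde y-y,\ v\cdot(y+\tilde y)=\tilde z-z\mid A_r\bigr).
\]
By Cauchy--Schwarz, the distance from $\nu$ to the uniform law is at most $(|R|^{r+1}\|\nu\|_2^2-1)^{1/2}$. Now average over $A_r$ and expand in characters. It suffices to show that
\[
|R|^{-r}\sum_{v\in R^r}\ \sum_{(w,\omega)\in R^r\times R\setminus\{0\}}|T(v,w,\omega)|
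\]
is negligible, where
\[
T(v,w,\omega)=\E\,e\bigl(w\cdot(A_rv+y-\tilde y)+\omega(v\cdot(y+\tilde y)+z-\tilde z)\bigr).
\]

In the symmetric model $T$ has one factor for each independent entry. The factor belonging to $y_i$ has modulus at most $1-\psi(w_i+\omega v_i)/4$.

In the graph model $A_r$ is the Laplacian of the graph induced on $[r]$ plus $\diag(s)$, where $s_i$ counts the neighbours of $i$ outside $[r]$. Given $s_i$, the variables $\eta_i=-y_i$ and $\tilde\eta_i=-\tilde y_i$ are independent Bernoulli variables with mean $\sigma_i=s_i/(n-r)$. Also $z$ is $\sum_i\eta_i$ plus an independent term. So $T$ has a factor for each pair in $[r]$, a factor for these independent terms, and for each $i$ the \emph{vertex factor}
\[
\E\,e\bigl(s_iv_iw_i+\eta_i(\omega-w_i-\omega v_i)+\tilde\eta_i(w_i-\omega v_i-\omega)\bigr).
\]
Here $\E\sigma_i(1-\sigma_i)\ge\alpha/2$, since $n-r\ge2$, and $\psi(x)=\alpha|1-e(x)|^2$. Averaging first over $\eta_i$ therefore bounds the modulus of this factor by $1-\psi(w_i+\omega v_i-\omega)/4$.

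The nondegenerate pairs $(v,w)$ are handled by \eqref{eq:dom} and \eqref{eq:nondeg}. For a degenerate pair, let $N_1\le R^2$ be the submodule generated by the $(v'_i,w'_i)$. Let $N_2$ be its orthogonal complement for the form $((a,b),(x,y))\mapsto ay+bx$, so that $|N_1||N_2|=|R|^2$. The pairs $(v_i,w_i)$ lie in a coset of $N_1$ on the first segment and in a coset of $N_2$ on the second. In the symmetric model both cosets contain zero.

There are $|R|^{O(1)}$ choices of $\omega$, $N_1$ and the cosets, and each allows at most $|R|^{r+1}$ pairs $(v,w)$. So it suffices to bound the mean of $|T|$ when the $(v_i,w_i)$ are independent and uniform in their cosets.

If $(x,y)\mapsto y+\omega x$ is nonzero on $N_1$ or on $N_2$, then the bounds above and \eqref{eq:mean} make this mean negligible. Otherwise $N_1=N_2=\{(x,-\omega x)\}$, and orthogonality gives $2\omega=0$. The $v_i$ are then uniform in $R$, and $w_i=a_k-\omega v_i$ on the $k$th segment, for constants $a_1,a_2$ that vanish in the symmetric model. Three cases remain.
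\begin{enumerate}
\item Suppose $\omega\ne0$. The map $x\mapsto\omega x^2$ is additive and nonzero. Apply \eqref{eq:fourier} and \eqref{eq:mean} to the diagonal entries in the symmetric model, whose coefficients are $-\omega v_i^2$. In the graph model use a maximal matching within one segment, whose coefficients are $-\omega(v_i-v_j)^2$.
\item Suppose $\omega=0$ and $a_1\ne a_2$. Argue in the same way with a maximal matching between the segments, whose coefficients are $(a_1-a_2)(v_i-v_j)$.
\item Suppose $\omega=0$ and $a_1=a_2=a\ne0$. The mean square over $v_i$ of the $i$th vertex factor is at most $\Pb(as_i=a\tilde s_i)\le1-\alpha$, where $\tilde s_i$ is an independent copy of $s_i$.
\end{enumerate}
In each case the mean is negligible. The only other possibility is $(w,\omega)=0$, which was excluded.
\end{proof}

We now prove Proposition~\ref{prop:moment}, writing $t=t_0$. The classification rests on the following form of the swapping lemma of \cite{Map}. The three lemmas in this section are proved in Section~\ref{sec:lo}.

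\begin{lemma}[Swapping]\label{lem:swap}
For $0<t\le1/2$ and $\gamma>0$ there are $0<s\le t/4$ and $\lambda\ge1$, depending only on $t$ and $\gamma$, with the following property. If every nonzero vector of a submodule $K$ has more than $\lambda/\alpha$ nonzero coordinates, then
\[
Z_t(K)-1\le\gamma\,(Z_s(K)-1).
\]
\end{lemma}

Fix $s$ and $\lambda$ corresponding to $\gamma=1/200$. We sort the modules $K=Rv+Rw$ into four classes.
\begin{description}
\item[sparse] Some nonzero $\theta\in K$ has $|\supp\theta|\le\lambda/\alpha$.
\item[unsaturated] $K$ is not sparse and $Z_t(K)>1.05$.
\item[semi-saturated] $K$ is in neither class above, and $\Psi(\theta)<\alpha n/16$ for some nonzero $\theta\in K$.
\item[saturated] $K$ is in none of the other classes.
\end{description}

\subsection{Saturated and semi-saturated modules}

The pairs $(v_i,w_i)$ generate a submodule $N\le R^2$ with $|N|=|K|$. There are at most $|R|^4$ such submodules, so
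\begin{equation}\label{eq:mainterm}
\sum_{v,w}|K|^{-n}\le|R|^4.
\end{equation}
A saturated $K$ has $Z_t(K)\le1+|R|^2e^{-t\alpha n/16}$, so these modules contribute a negligible amount.

To enumerate the semi-saturated pairs, fix $N$ and choose the $(v_i,w_i)$ independently and uniformly in $N$. If $(a,b)\in R^2$ does not annihilate $N$, then the coordinates of $av+bw$ are independent and uniform in a nonzero subgroup. At least half of that subgroup has $\psi\ge\alpha/4$. Otherwise each of its elements would be a sum of two elements with $\psi<\alpha/4$, contradicting \eqref{eq:mean}. Hoeffding's inequality gives $\Pb(\Psi(av+bw)<\alpha n/16)\le e^{-n/8}$. The semi-saturated pairs therefore contribute at most $|R|^6e^{-n/8}1.05^n$, which is negligible.

\subsection{Unsaturated modules}

Here we need a version of Odlyzko's bound for a vector conditioned to be orthogonal to $K$. The next lemma supplies it.

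\begin{lemma}[Swapping in many dimensions]\label{lem:many}
There are absolute constants $c_0>0$ and $k_0\ge20$ with the following property. Let $K\le K'\le R^n$, where $K$ has two generators and $K'/K$ is a vector space of dimension $k\ge k_0$ over a residue field $R/\m$ of size $q$. Then for $0<t\le1/2$,
\[
\rho_t(K')\le q^{-k/20}\rho_{t/4}(K)+2e^{-c_0t\alpha k}\rho_{t/4}(K').
\]
\end{lemma}

For unsaturated $K$, Lemma~\ref{lem:swap} gives $D=D(K):=\log(\rho_s(K)/\rho_t(K))\ge2$. Let $M$ be an $n\times n$ matrix whose first $\lceil n/2\rceil$ rows are $s$-lazy and whose other rows are $t$-lazy. Counting pairs of kernel vectors gives
\begin{equation}\label{eq:count}
\sum_{v,w}\Pb(MK=0)\;\E\bigl[|\ker M|^{-2}\mid MK=0\bigr]=1,
\end{equation}
and $\Pb(MK=0)\ge\rho_t(K)^ne^{Dn/2}$.

Condition on $MK=0$, which keeps the rows independent, and fix $\m$. The corank of $M$ modulo $\m$ is the number of rows that lie in the span of earlier rows. Row $i$ does so exactly when it is orthogonal to the space $U\le R[\m]^n$ of vectors orthogonal to the earlier rows. We have $\dim U\ge j:=n-i+1$.

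For an $s$-lazy row, Odlyzko's bound shows that the conditional probability of this event is at most $|R|^2(1-s\alpha)^{n/2}\le1/n$. For a $t$-lazy row it equals $\rho_t(K+U)/\rho_t(K)$. The quotient $(K+U)/K$ has dimension at least $j-2$, so Lemma~\ref{lem:many} bounds this ratio by $\min(1,Ce^{D-c\alpha j})$. Summing over $j$, the expected corank is $O(D/\alpha)$.

Summing over the local factors of $R$, the conditional mean of $\log|\ker M|$ is $O(D\log|R|/\alpha)$. This is at most $Dn/8$ if $d_0$ is small. Jensen's inequality and \eqref{eq:count} now give
\[
\sum_{(v,w)\text{ unsaturated}}\rho_t(K)^ne^{D(K)n/4}\le1.
\]
So the unsaturated pairs contribute at most $e^{-n/2}$.

\subsection{Sparse modules}

\begin{lemma}[Littlewood--Offord]\label{lem:lo}
For $\theta\in R^n$ and $0<t\le1/2$,
\[
\rho_t(\theta)\le1-\tfrac14\min\bigl(t\alpha|\supp\theta|,\tfrac14\bigr).
\]
\end{lemma}

Suppose $0\ne\theta\in K$ has support $S_1$ of size at most $\lambda/\alpha$. Delete the coordinates in $S_1$, and let $K_1$ and $K^\circ$ be the image and the kernel of this projection of $K$. As $f_t$ is the Fourier transform of a probability measure, its sum over a coset of $K^\circ$ in $R^{S_1}$ is at most $Z_t(K^\circ)$. Hence
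\[
\rho_t(K)\le\rho_t(K^\circ)\rho_t(K_1)\le\rho_t(\theta)\rho_t(K_1)\le e^{-c\alpha|S_1|}\rho_t(K_1).
\]

Repeat this until the module is no longer sparse. Each step at least halves its size, so the number $\sigma$ of deleted coordinates is at most $2(\lambda/\alpha)\log_2|R|\le n/2$. By \eqref{eq:mainterm} and the three cases already treated, the sum of $\rho_t^{\,n-\sigma}$ over the pairs in $R^{n-\sigma}$ that are not sparse is at most $2|R|^4$. The sparse pairs therefore contribute at most
\[
2|R|^4\sum_{\sigma\ge1}\bigl(n|R|^2e^{-c\alpha n}\bigr)^\sigma,
\]
which is negligible. This proves Proposition~\ref{prop:moment}.\qed

\section{Littlewood--Offord theorems over finite rings}\label{sec:lo}

We use Kneser's theorem \cite[Theorem 5.5]{TVbook} in the following form. If $B,B'$ are nonempty subsets of a finite abelian group and no nonzero translation fixes $B+B'$, then $|B+B'|\ge|B|+|B'|-1$. Applying sumset estimates to level sets of a Fourier transform is an idea of Hal\'asz \cite{Hal}.

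\subsection{Small supports}

\begin{proof}[Proof of Lemma~\ref{lem:lo}]
For $i\in\supp\theta$, the probability $p_i$ that $Y_i\theta_i\ne0$ lies in $[t\alpha,1/2]$. Since $\rho_t(\theta)$ is the mean of $f_t(x\theta)$ over $x\in R$, deleting coordinates can only increase it. We may therefore assume that $\min(t\alpha|\supp\theta|,1/4)\le\sum p_i\le3/4$, where the sum is over the retained coordinates. The probability that exactly one term $Y_i\theta_i$ is nonzero is then at least $\frac14\sum p_i$.
\end{proof}

\subsection{Swapping}

\begin{proof}[Proof of Lemma~\ref{lem:swap}]
Choose an integer $j\ge\max(2,2/\gamma)$. Put $s=t/(2j^2)$, and take $\lambda$ with $e^{-t\lambda/(2j^2)}\le\gamma/2$. List the nonzero vectors $\theta^{1},\theta^{2},\dots$ of $K$ so that $a_i=\Psi(\theta^{i})$ is nondecreasing. By \eqref{eq:mean}, every nonzero subgroup of $K$ contains a vector with $\Psi>\lambda$.

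Suppose $a_i\le\lambda/j^2$. A sum of at most $j$ copies of the set $\{0,\theta^1,\dots,\theta^i\}$ lies in $\{\Psi\le j^2a_i\}$. It contains zero and hence its own stabilizer, so the stabilizer is trivial. By Kneser's theorem the $j$-fold sum has at least $ij+1$ elements, so $a_{ij}\le j^2a_i$. It follows that
\[
f_t(\theta^i)\le e^{-ta_i}\le\frac1j\sum_{(i-1)j<l\le ij}f_s(\theta^l).
\]
If instead $a_i>\lambda/j^2$, then $f_t(\theta^i)\le\frac\gamma2e^{-ta_i/2}\le\frac\gamma2f_s(\theta^i)$. Now sum over $i$.
\end{proof}

\subsection{Swapping in many dimensions}

We begin with a discrete counterpart of the compression argument in \cite{HKSS}.

\begin{lemma}\label{lem:compress}
There is an absolute $\eps_0>0$ such that the following holds for all large $\ell$. Let $W\le R[\m]^n$ have dimension $\ell$ over $R/\m\cong\F_q$. If $T\subseteq W$ has more than $q^{0.9\ell}$ elements and $\Psi\le\eps_0\alpha\ell$ on $T$, then $|T+T|\ge2^{\ell/20}|T|$.
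\end{lemma}

\begin{proof}
Projecting injectively onto $\ell$ coordinates, we may assume $W=R[\m]^\ell$. Let $\Sigma=\{\psi<\alpha/16\}$. By \eqref{eq:mean}, the set $\Sigma+\Sigma-\Sigma-\Sigma$ contains no nonzero subgroup. So Kneser's inequality applies to any two nonempty subsets of $\Sigma$.

Each vector of $T$ has at most $16\eps_0\ell$ coordinates outside $\Sigma$. For small $\eps_0$ we can therefore find $I\subseteq[\ell]$ with $|I|\le\ell/100$, and $T_1\subseteq T$ with $|T_1|\ge2^{-\ell/100}|T|$, such that all coordinates of $T_1$ outside $I$ lie in $\Sigma$.

For $B\subseteq R[\m]^\ell$ define $\mathsf D(B)\subseteq\{0,\dots,q-1\}^\ell$ recursively. For $\ell=0$ let $\mathsf D(B)=B$. Otherwise let $B_a$ be the fibre of $B$ with first coordinate $a$, and declare
\[
(j,y)\in\mathsf D(B)\iff\#\{a:y\in\mathsf D(B_a)\}>j.
\]
By induction $|\mathsf D(B)|=|B|$, the map $\mathsf D$ preserves inclusions, and $\mathsf D(B)$ is closed under decreasing coordinates.

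Let $\oplus$ denote the maximum in the coordinates in $I$ and the sum in the others. If the coordinates of $B$ and $B'$ outside $I$ lie in $\Sigma$, then
\[
\mathsf D(B)\oplus\mathsf D(B')\subseteq\mathsf D(B+B').
\]
To see this, take $(j,y)\in\mathsf D(B)$ and $(j',y')\in\mathsf D(B')$. Whenever $y\in\mathsf D(B_a)$ and $y'\in\mathsf D(B'_{a'})$, induction gives $y\oplus y'\in\mathsf D((B+B')_{a+a'})$. The number of such sums $a+a'$ always exceeds $\max(j,j')$. By Kneser's inequality it exceeds $j+j'$ when the first coordinate is outside $I$.

The vectors $x\oplus(x-1_S)$, with $x\in\mathsf D(T_1)$ and $S\subseteq\supp x\setminus I$, are distinct. At most $2^{0.47\ell}q^{0.1\ell}\le|T_1|/2$ vectors $x$ have support smaller than $\ell/10$. Hence
\[
|T+T|\ge\tfrac12|T_1|\,2^{\ell/10-|I|}\ge2^{\ell/20}|T|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Let $B(x)=\{\theta\in K':\Psi(\theta)\le x^2\}$, and put $a^2=2c_0\alpha k$ with $c_0$ small. Splitting the sum at $B(a)$ gives
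\[
Z_t(K')\le|B(a)|+e^{-ta^2/2}Z_{t/4}(K').
\]
If $|B(9a)|\ge2^{k/100}|B(a)|$, then $Z_{t/4}(K')\ge e^{-81ta^2/2}|B(9a)|\ge e^{ta^2/2}|B(a)|$, and we are done. So assume the opposite. As $|K'|=q^k|K|$, it suffices to prove
\begin{equation}\label{eq:ball}
|B(a)|\le q^{0.95k}Z_{t/4}(K).
\end{equation}

Choose a maximal set $X\subseteq B(8a)$ for which the translates $x+B(a)$ are disjoint. Then $|X|\le2^{k/100}$ and $B(8a)\subseteq X+B(2a)$. The space $W=K'\cap R[\m]^n$ has dimension between $k$ and $k+2$. Put $T=B(4a)\cap W$. Each translate of $B(2a)$ meets $W$ within a translate of $T$, so $|T+T|\le|X||T|$. Lemma~\ref{lem:compress} now gives $|T|\le q^{0.9(k+2)}$. If $R$ is a field, then $B(a)\subseteq T$ and \eqref{eq:ball} follows.

Suppose $R=\Z/m\Z$, so that $q=p$ is prime. Write $B=B(2a)$ and $j\cdot B=\{j\theta:\theta\in B\}$. If $j\cdot B\subseteq X_j+B$, then both $2j\cdot B$ and $(2j+1)\cdot B$ lie in $2\cdot X_j+X+B$. Following the binary expansion of $p$, as in Bukh \cite{Bukh}, we cover $p\cdot B$ by $|X|^{\log_2p}\le p^{k/100}$ translates of $B$. Since $p\cdot B\subseteq K$,
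\[
|p\cdot B|\le p^{k/100}|B(4a)\cap K|\le p^{k/100}e^{8ta^2}Z_{t/4}(K).
\]
Each fibre of multiplication by $p$ on $B$ lies in a translate of $T$. Thus $|B|\le|T||p\cdot B|$, which gives \eqref{eq:ball} for small $c_0$ and large $k_0$.
\end{proof}

\section{Large fields}\label{sec:large}

Fix $d>0$. Constants in this section may depend on $d$, which will be absolute in our applications. In the symmetric model, let $\mathcal P=\{\F_q\}$ with $q\ge e^{d\alpha n}$, condition on the diagonal of $A$, and fix $b\in\F_q^n$. In the graph model, let $A$ now be the full Laplacian $L$, let $b=0$, and let $\mathcal P$ consist of $\Q$ and all $\F_p$ with $p\ge e^{d\alpha n}$.

\begin{proposition}\label{prop:large}
There are $\eps,c_1>0$ such that the following holds outside an event of negligible probability. Let $v$ be any solution of $Av=b$ over a finite field in $\mathcal P$ that is nonzero, and nonconstant in the graph model. Then for every $E\subseteq[n]$ with $|E|\le\eps n$,
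\[
\rho_{1/2}(v|_{E^c})\le e^{-c_1\alpha n}.
\]
\end{proposition}

We treat all primes at once by letting part of the matrix produce a short list of them, as Nguyen and Wood do \cite{NW22}. Consider an integer matrix with at most $n$ columns and with rows of Euclidean length at most $2n$. Its \emph{critical fields} are $\Q$ and those $\F_p$ over which its rank is smaller than over $\Q$. By Hadamard's inequality there are at most $n^2$ of them. In the symmetric model we declare $\F_q$ to be the only critical field. In the graph model, Odlyzko's bound and Lemmas~\ref{lem:many} and~\ref{lem:lo} apply to rational subspaces, by reduction modulo a sufficiently large prime.

\subsection{Sparse solutions}\label{sec:sparse}

We claim that there is an absolute $0<\delta\le1/10$ such that, outside an event of negligible probability, no vector $v$ over a field in $\mathcal P$ has $Av=b$ and $1\le|\supp v|\le\delta n$.

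Suppose $v$ has support $S$ of size $\sigma$. The rows outside $S$ give equations for $v|_S$ with independent coefficients. We can choose $\sigma$ of these equations that imply all the others over one of their critical fields, and that have a solution of full support there. This is clear in the symmetric model. In the graph model the system has rank less than $\sigma$ over the field of $v$. If its rational rank is larger, we take a basis together with an equation that raises the rational rank. If the ranks agree, then $v|_S$ lifts to an integer solution and we use $\Q$.

Condition on the chosen equations, and fix a critical field and a solution of full support. By Lemma~\ref{lem:lo}, applied to the remaining equations, the total probability is at most
\[
\sum_{1\le\sigma\le\delta n}\binom n\sigma^2n^2\exp\Bigl(-\frac n8\min\Bigl(\frac{\alpha\sigma}2,\frac14\Bigr)\Bigr).
\]
This is negligible for small $\delta$.

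\subsection{The corank of a lazy matrix}

The next proof follows the thin and thick dichotomy of \cite{KKS,HKSS}.

\begin{lemma}\label{lem:tail}
For $0<s\le1/2$ there is $d_1=d_1(s,d)>0$ such that $\Lambda=e^{d_1\alpha n}$ satisfies $\Lambda^8\le\min(2^n,e^{d\alpha n}/2)$ and the following holds. Let $H$ be an $s$-lazy $h\times h$ matrix with $n/3\le h\le n/2$, and let $\kappa$ be its largest corank over the fields in $\mathcal P$. Then $\E\Lambda^{4\kappa}\le3^n$.
\end{lemma}

\begin{proof}
Choose a field attaining $\kappa$, preferring $\Q$ when possible, and let $V$ be the row space over that field. Suppose $\kappa=k\ge k_0$. Say that a set of vectors \emph{lists} its spans over its critical fields. Lazy vectors that are linearly independent in $V$ can be extended, using rows of $H$, to a set of at most $h-k+1$ vectors that lists $V$. Indeed, complete them to a basis and, if needed, add a row that raises the rational rank.

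First consider spaces with $\rho_s(V^\perp)\le\Lambda^{-8}$. Some $h-k+1$ rows list $V$ and the other rows lie in it. The probability of this is at most $2^hn^2\Lambda^{-8(k-1)}\le2^hn^2\Lambda^{-4k}$.

Next fix a space $V_0$ of codimension $k$ with $\rho_s(V_0^\perp)>\Lambda^{-8}$. Lemma~\ref{lem:many} with $K=0$ gives $\rho_s(V_0^\perp)\le4e^{-c_0s\alpha k}\rho_{s/4}(V_0^\perp)$. Draw $j=\lfloor h/2\rfloor$ additional $(s/4)$-lazy vectors. Given that they lie in $V_0$, they are dependent with probability at most $j\Lambda^8(1-s\alpha/4)^{h/2}\le1/2$. Therefore
\[
\tfrac12\rho_{s/4}(V_0^\perp)^j\,\Pb(V=V_0)\le\rho_s(V_0^\perp)^j\sum_{|I|\le h-j}\Pb(\text{the new vectors and the rows in $I$ list }V_0).
\]
Summing over the fields and over $V_0$, these spaces have total probability at most $2n^22^h(4e^{-c_0s\alpha k})^j$. For small $d_1$ this is at most $2n^24^h\Lambda^{-4k}$. Hence $\E\Lambda^{4\kappa}\le\Lambda^{4k_0}+3n^32^n\le3^n$.
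\end{proof}

\subsection{Unsaturated solutions}

We need a fact from linear algebra. Let $A$ be symmetric, let the principal submatrix $A_{JJ}$ be invertible, and suppose the rows in $J\cup I$ are linearly independent. Then
\begin{equation}\label{eq:extend}
A_{J'J'}\text{ is invertible for some }J'\supseteq J\cup I\text{ with }|J'|\le|J|+2|I|.
\end{equation}
Indeed, enlarge $J$ inside $J\cup I$ as far as possible while keeping its block invertible, and pass to the Schur complement. Its block on the remaining part $I_1$ of $I$ is zero, because a nonzero symmetric matrix has an invertible principal block of size $1$ or $2$. Its rows in $I_1$ are independent, so some block $I_1\times I_2$ is invertible, with $I_2$ disjoint from $I_1$. Now adjoin $I_1\cup I_2$.

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Put $t=t_0$ and $\eps=\delta/100$. Apply Lemma~\ref{lem:swap} with parameters $t/16$ and $\gamma=\frac12\cdot10^{-6}$, and call the resulting laziness $4s$. Take $\Lambda$ from Lemma~\ref{lem:tail} for this $s$, and let $c_1=\eps d_1$.

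Let $\Omega$ be the event that some solution $v$ violates the conclusion, that the claim of Section~\ref{sec:sparse} holds for both right sides $b$ and $0$, and, in the graph model, that $\mathcal G$ is connected. The last two conditions fail with negligible probability, so it suffices to bound $\Pb(\Omega)$. On $\Omega$, any $\delta n$ or fewer rows of $A$ are independent, by symmetry of $A$.

In the graph model we may subtract constants from $v$, so $v$ takes no value more than $(1-\delta)n$ times. After a random relabelling of the vertices, $v$ has at least $\delta n/3$ nonzero consecutive differences with probability at least $\delta/2$. The law of $\mathcal G$ is invariant under relabelling. So at the cost of a factor $2/\delta$ we include this property in $\Omega$. For each outcome in $\Omega$ fix such a $v$, its field $\F$, and its set $E$.

\emph{Removing exceptional coordinates.} For $|J|\le\delta n$, use the notation of Section~\ref{sec:twosided} on the index set $J^c$, and write $g_t(J,x)=g_t(x|_{J^c})$. By Fourier inversion and \eqref{eq:dom}, every fixed $x$ satisfies
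\begin{equation}\label{eq:cond}
\Pb(Ax=b\mid\text{the rows in }J)\le g_t(J,x).
\end{equation}
Call $J$ \emph{admissible} if $|J|\le\delta n$ and $A_{JJ}$ is invertible over $\F$. By \eqref{eq:extend} there is an admissible $J_0\supseteq E$ with $|J_0|\le2\eps n$. For this set, $\Psi(av')$ and $\Psi(av'')$ are at most $4\Psi(av|_{E^c})$ for every scalar $a$. Also
\[
\Phi_t(v,w)\ge\exp\Bigl(-4t\sum_j\Psi(w''_jv')-4t\sum_i\Psi(w'_iv'')\Bigr).
\]
Averaging over $w$ gives $g_t(J_0,v)\ge\rho_{1/2}(v|_{E^c})^n\ge\Lambda^{-\eps n}$.

Now choose an admissible $J$ that maximizes $g_t(J,v)\Lambda^{-|J|}$. Comparing with $J_0$ gives
\begin{equation}\label{eq:J}
|J|\le3\eps n,\qquad g_t(J,v)\ge\Lambda^{-3\eps n}.
\end{equation}
From now on $x',x''$ and $h_1,h_2$ refer to this $J$.

\emph{Swapping.} We claim that
\begin{equation}\label{eq:gain}
g_t(J,v)\le100^{-n}g_s(J,v).
\end{equation}
One of $v',v''$, say $v''$, has at least $\delta n/8>\lambda/\alpha$ nonzero coordinates. Since $g_t(J,v)\le\rho_t(v'')^{h_1}$ and $h_1\ge n/3$, we have $Z_t(v'')\ge|\F|/\Lambda\ge2$. Lemma~\ref{lem:swap} then gives $Z_{t/16}(v'')\le2\gamma Z_{4s}(v'')$.

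For a vector $u$, let $F(a)=\Psi(av''+u)$ attain its minimum $F_0$ at $a_0$. Subadditivity gives
\[
\tfrac12F_0+\tfrac18\Psi((a-a_0)v'')\le F(a)\le2F_0+2\Psi((a-a_0)v'').
\]
Consequently
\[
\sum_af_t(av''+u)\le e^{-tF_0/2}Z_{t/16}(v'')\le2\gamma e^{-4sF_0}Z_{4s}(v'')\le2\gamma\sum_af_s(av''+u).
\]
For fixed $w''$, the sum over $w'$ in \eqref{eq:g} is a product of at least $n/3$ sums of this kind. This proves \eqref{eq:gain}.

\emph{Double counting.} Draw an independent $s$-lazy $h_1\times h_2$ matrix $H$, and let $\kappa$ be as in Lemma~\ref{lem:tail} for its leading square block. That lemma and \eqref{eq:J} give $\Pb(\kappa>\eps n)\le3^n\Lambda^{-4\eps n}\le g_s(J,v)/2$. So on $\Omega$,
\begin{equation}\label{eq:weight}
1\le2\,\E_H\left[\frac{1\{Hv''=0,\ H^Tv'=0,\ \kappa\le\eps n\}}{g_s(J,v)}\right].
\end{equation}

Suppose the event in this indicator holds. For $J'\supseteq J$ consider the system
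\begin{equation}\label{eq:system}
Hx''=0,\qquad H^Tx'=0,\qquad(Ax)_i=b_i\quad(i\in J'),
\end{equation}
which $v$ solves. For $J'=J$ its solution set has dimension at most $2\kappa+3$, because $x|_{J^c}$ determines $x|_J$. After adding at most $2\kappa+3$ further rows, the system implies $Ax=b$ over $\F$.

In the graph model its rank over $\F$ is then at most $n-2$, as both $v$ and the constants solve it. But $L$ has rational rank $n-1$. So after at most one more row, $\F$ is a critical field. By \eqref{eq:extend} we can enlarge the chosen rows to an admissible set $J'$ with $|J'\setminus J|\le4\kappa+8$, and both properties persist. The maximality of $J$ and \eqref{eq:gain} show that $x=v$ satisfies
\begin{equation}\label{eq:ratio}
g_t(J',x)\le100^{-n}\Lambda^{4\kappa+8}g_s(J,x).
\end{equation}

Now take expectations in \eqref{eq:weight} and sum over the at most $3^n$ pairs $J\subseteq J'$. For each pair, condition on $H$ and on the rows in $J'$, and sum over the at most $n^2$ finite critical fields of \eqref{eq:system}. Among the solutions of \eqref{eq:system} that satisfy \eqref{eq:ratio}, let $x^*$ minimize $g_s(J,x^*)$. This vector is determined by the conditioning. A contributing outcome has $Ax^*=b$ and weight at most $1/g_s(J,x^*)$. By \eqref{eq:cond} and \eqref{eq:ratio}, the conditional contribution is at most $100^{-n}\Lambda^{4\kappa+8}$. Lemma~\ref{lem:tail} finally gives
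\[
\Pb(\Omega)\le2\cdot3^n\cdot n^2\cdot100^{-n}\Lambda^8\cdot3^n,
\]
which is negligible.
\end{proof}

\subsection{Completion of Theorem~\ref{thm:field}}

Let $q>e^{d_0\alpha n}$. The limit law has mass $1-O(1/q)$ at zero, so we must show that $A$ is singular with negligible probability. Let $r\ge\lfloor n/4\rfloor$, and let $(y,z)$ be the last column of $A_{r+1}$. Each assertion below holds outside an event of negligible probability.

If $A_r$ has a nonzero kernel vector $v$, Proposition~\ref{prop:large} with $b=0$ shows that $y\cdot v\ne0$. The corank then falls by one.

If $A_r$ is invertible, then $A_{r+1}$ is singular only when $Q(y):=y^TA_r^{-1}y$ equals $z$. In characteristic two, $Q(y)=(v\cdot y)^2$, where $A_rv=b$ and $b_i^2=A_{ii}$. The vector $b$ is nonzero and depends only on the diagonal. So Proposition~\ref{prop:large} shows that $Q(y)\ne z$.

In odd characteristic we decouple as in \cite{CTV}. Obtain $\tilde y$ from $y$ by resampling a fixed set $E$ of $\lfloor\eps r\rfloor$ coordinates. Cauchy--Schwarz gives
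\[
\Pb(Q(y)=z\mid A_r,z)^2\le\Pb(Q(y)=Q(\tilde y)\mid A_r).
\]
The vector $b=y-\tilde y$ is nonzero and independent of $A_r$. Given both samples on $E$, the event on the right prescribes the scalar product of $y|_{E^c}$ with $(A_r^{-1}b)|_{E^c}$. By Proposition~\ref{prop:large} it has negligible probability.

The corank is at most $n/4$ at the start. It therefore reaches zero and stays there.\qed

\section{Probability that the sandpile group is cyclic}

Call a prime $p$ \emph{bad} if $S(\mathcal G)\otimes\F_p$ has dimension at least two. Equivalently, the kernel of $L$ over $\F_p$ has dimension at least three. The sandpile group is cyclic exactly when no prime is bad.

\subsection{Large primes}

\begin{proposition}\label{prop:bad}
For each fixed $d>0$, the probability that some prime $p\ge e^{d\alpha n}$ is bad is negligible, with constants depending on $d$.
\end{proposition}

Following Nguyen and Wood \cite{NW25}, we reshuffle the neighbours of two vertices. In a sparse graph this involves only about $\alpha n$ coordinates of a kernel vector, and Proposition~\ref{prop:large} gives no information about so small a set. We bridge the gap by using many pairs of vertices at once, together with a polynomial form of Odlyzko's bound.

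\begin{lemma}\label{lem:poly}
Let $F_1,\dots,F_N$ be independent random polynomials of degree at most two in $k$ variables over $\F_p$, and let $0<\beta\le1$. Suppose that $\Pb(F_i(x)=0)\le\beta$ for all $i$ and all $x$ in a set $U\subseteq\F_p^k$. Then the $F_i$ have a common zero in $U$ with probability at most $2^{N+k}\beta^{N-k}$.
\end{lemma}

\begin{proof}
Let $X$ be an irreducible affine variety of dimension $j$ over $\overline{\F}_p$. We show by induction on $N$ that a common zero in $X\cap U$ has probability at most $(\deg X)2^{N+j}\beta^{N-j}$. This is trivial if $N=0$ or if $X\cap U$ is empty.

Otherwise $F_1$ vanishes identically on $X$ with probability at most $\beta$. When it does not, B\'ezout's theorem \cite[Theorem I.7.7]{Har} shows that its zero set in $X$ consists of components of dimension $j-1$ and total degree at most $2\deg X$. By induction each case contributes at most half of the stated bound.
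\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
Take $\eps$ and $c_1$ from Proposition~\ref{prop:large}, and put
\[
\ell=\lceil10/\eps\rceil,\qquad\tau=1/(2\ell),\qquad\beta=e^{-\tau c_1\alpha n}.
\]
Since $f_\tau\le f_{1/2}^{\,\tau}$, Jensen's inequality gives $\rho_\tau\le\rho_{1/2}^{\,\tau}$.

For distinct vertices $a,b$, let $M$ be $L$ with the rows and columns $a,b$ deleted. Let $S_{ab}$ be the set of other vertices adjacent to exactly one of $a,b$. Given the integer matrix $M$, the indicators $\xi_{ai}$ are independent fair bits for $i\in S_{ab}$, and they are determined for the other $i\ne a,b$. Let $\varrho_{ab}(x)$ be the largest atom of the sum of $x$ over a uniformly random subset of $S_{ab}$.

Call $(a,b)$ \emph{exceptional} if $\det M\ne0$ and, over some $\F_p$, every $x\in\ker M$ satisfies $\sum_i\xi_{ai}x_i=0$ while some $x\in\ker M$ has $\varrho_{ab}(x)<\beta^{1/8}$. At most $n^2$ primes divide a nonzero $\det M$. So an exceptional pair exists with probability at most $n^4\beta^{1/8}$.

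Assume that there is no exceptional pair, that $\mathcal G$ is connected, and that the conclusion of Proposition~\ref{prop:large} holds. Suppose $p\ge e^{d\alpha n}$ is bad. Then $p\le n^n$, as $p$ divides the number of spanning trees. Choose two kernel vectors of $L$ that are independent modulo constants, and view them as a map $\varphi:[n]\to\F_p^2$.

By Proposition~\ref{prop:large}, $\varphi$ is not constant outside any set of at most $\eps n$ vertices. We can therefore choose $\lfloor\eps n/2\rfloor$ disjoint pairs $(a,b)$ with $\varphi(a)\ne\varphi(b)$. Let $E$ be their union. For each pair,
\[
x^{ab}_i=\det\bigl(\varphi(i)-\varphi(a),\ \varphi(b)-\varphi(a)\bigr)
\]
defines a nonconstant kernel vector of $L$ that vanishes at $a$ and $b$. Its coordinates are quadratic in $\varphi$.

Any $x\in\ker M$, extended by zero, has $Lx$ proportional to $1_a-1_b$. Taking scalar products with the two coordinates of $\varphi$ shows that $Lx=0$, and in particular $\sum_i\xi_{ai}x_i=0$. Connectivity gives $\det M\ne0$ over $\Z$. Since the pair is not exceptional, we conclude that
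\begin{equation}\label{eq:tension}
\varrho_{ab}(x^{ab})\ge\beta^{1/8},\qquad\text{whereas}\qquad\rho_\tau(x^{ab}|_{E^c})\le\beta.
\end{equation}

Fix $p$ and the pairs, in one of at most $n^{2n}$ ways. Let $\mathcal B$ be the event that some $\varphi$ satisfies \eqref{eq:tension} for all these pairs. The sets $S_{ab}\setminus E$ are independent random subsets of $E^c$ of density $2\alpha$. We can therefore couple each of them to contain $\ell$ independent random subsets of density $2\alpha/\ell$. On each such subset place independent differences of two fair bits, and put zeros elsewhere. This produces at least $4n$ independent $\tau$-lazy vectors $Y$, each attached to a pair. Keep exactly $4n$ of them.

Condition on a graph in $\mathcal B$ and on the subsets, and fix a suitable $\varphi$. Deleting terms from a random subset sum cannot decrease its largest atom. So each equation $Y\cdot x^{ab}=0$ holds with probability at least $\beta^{1/4}$, and all of them hold with probability at least $\beta^n$.

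Without conditioning, these are $4n$ independent quadratic equations in the $2n$ coordinates of $\varphi$. Apply Lemma~\ref{lem:poly} to the deterministic set of those $\varphi$ that satisfy the second inequality of \eqref{eq:tension} for every pair. We obtain $\Pb(\mathcal B)\beta^n\le64^n\beta^{2n}$. The union over $p$ and the pairs has probability at most $(64n^2\beta)^n$, which is negligible.
\end{proof}

\subsection{Small primes}

The probability that $\Gamma_p$ is not cyclic is
\[
\delta_p=1-\Bigl(1+\frac1{p-1}\Bigr)\prod_{i\ge1}(1-p^{1-2i})=1-\prod_{i\ge1}(1-p^{-2i-1})\le p^{-5/2}.
\]
For squarefree $m$ put $\delta_m=\prod_{p\mid m}\delta_p$. By Theorem~\ref{thm:local} there is an absolute $d>0$ such that, with $P=e^{d\alpha n}$,
\[
\Pb(\text{every }p\mid m\text{ is bad})=\delta_m+O(P^{-4})\qquad\text{for squarefree }m\le P^2.
\]

Let $N$ be the product of the bad primes up to $P$. If $N>P$, then $N$ has a divisor in $(P,P^2]$, so
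\[
\Pb(N>P)\le\sum_{m>P}m^{-5/2}+O(P^{-2})=O(P^{-3/2}).
\]
With $\mu$ the M\"obius function, the sum $\sum_{m\mid N,\ m\le P}\mu(m)$ equals the indicator of $N=1$ when $N\le P$. Its absolute value is always at most $P$. Therefore
\[
\Pb(N=1)=\sum_{m\le P}\mu(m)\delta_m+O(P^{-1/2})=\prod_p(1-\delta_p)+O(P^{-1/2}).
\]
The product equals $\prod_{i\ge1}\zeta(2i+1)^{-1}$. Proposition~\ref{prop:bad} disposes of the primes above $P$, and Theorem~\ref{thm:cyclic} follows.\qed

\end{document}
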